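\documentclass[11pt]{article}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tf}{\operatorname{tf}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\sd}{\mathsf d}
\newcommand{\sj}{\mathsf j}
\newcommand{\sw}{\mathsf w}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\setlist[enumerate]{label=\textup{(\roman*)},itemsep=1pt}

\title{Unique Determination of Lam\'e Parameters of Low Sobolev Regularity in Three Dimensions}
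\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove two uniqueness theorems for isotropic elasticity on a bounded Lipschitz domain of $\R^3$. First, the static Dirichlet-to-Neumann map determines Lam\'e parameters of class $H^s$ for every $s$ above the scaling-critical value $3/2$. One positive frequency determines a bounded measurable density as well. Second, two frequencies determine both wave speeds when the shear modulus is continuous and of class $H^s$ for some $s>1$. Here the first Lam\'e parameter is only bounded and measurable, and the density may jump. For known density this gives both Lam\'e parameters, down to the Sobolev order at which uniqueness is known for scalar conductivities. The conjugated Lam\'e operator is inverted only outside a subspace whose dimension is small compared with the number of resonant modes. A symbol calculus modulo such subspaces still realizes all transport amplitudes by exact elastic solutions.
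\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{The elastic model and the inverse problem}

Let $\Omega\subset\R^3$ be a bounded Lipschitz domain. A \emph{medium} is a triple $\lambda,\mu,\rho\in L^\infty(\Omega;\R)$ such that $\mu$, $3\lambda+2\mu$ and $\rho$ have positive lower bounds. Displacements at frequency $\omega\ge0$ solve
\begin{equation}\label{eq:lame}
Lu+\omega^2\rho u=0,\qquad Lu=\Div\bigl(\lambda(\Div u)I+2\mu\,\eps(u)\bigr),
\end{equation}
where $\eps(u)$ is the symmetric gradient. We only consider frequencies at which the Dirichlet problem is uniquely solvable in $H^1(\Omega)$. The static case $\omega=0$ is always one of them. The Dirichlet-to-Neumann map
\[
\Lambda^\omega:H^{1/2}(\partial\Omega;\C^3)\to H^{-1/2}(\partial\Omega;\C^3)
\]
sends the boundary displacement to the weak traction. Its definition involves no derivative of the coefficients. We ask how little regularity suffices for it to determine them.

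\subsection{Existing results and discussions}

For conductivities in dimension at least three, the smooth theorem of Sylvester and Uhlmann \cite{SU} was extended to $C^1$ by Haberman and Tataru \cite{HT} and to the Lipschitz class by Caro and Rogers \cite{CR}. Haberman \cite{Hab} reached the critical space $W^{1,n}$ for $n=3,4$. Chen, Jiang, Liu and Tao recently proved uniqueness for uniformly elliptic conductivities in $W^{1,2}$ \cite{CJLT1}, and nonuniqueness in $W^{1,p}$ for every $p<2$ \cite{CJLT2}.

In three-dimensional elasticity, the theorems of Nakamura and Uhlmann \cite{NU} and of Eskin and Ralston \cite{ER} require a nearly constant shear modulus. Global uniqueness for smooth Lam\'e parameters was obtained in 2026 by Diao and Durdiev \cite{DD} and by OpenAI \cite{OAI}. Diao, Dong, Durdiev and Zhou \cite{DDDZ} treated one positive frequency with $\lambda,\mu\in C^{16}$ and $\rho\in C^{15}$. Logarithmic stability in classes with at least three derivatives is proved in \cite{DD2}, and smooth moduli are reconstructed in \cite{LLLN}.

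Two features separate the elastic problem from the scalar one at low regularity. The complex characteristics are multiple, so the transport system contains terms quadratic in $\nabla\mu$. That system is also non-abelian, so the boundary data do not directly give a Fourier or Radon transform of the unknowns.

\paragraph*{Relation to earlier methods.}
The idea of inverting a conjugated operator outside an exceptional subspace of controlled dimension is due to \cite{CJLT1}. Our weighted spaces and the averaging over phases come from \cite{HT}. The four-component reduction is a form of that in \cite{AITY}. Relative transports holomorphic in the null direction go back to Eskin \cite{Esk}, and their construction and rigidity for smooth elastic media are due to \cite{DD,OAI}; see also \cite{LLLN}. Approximation up to small norm and small rank is the notion used for locally Toeplitz sequences \cite{GS}. Two frequencies were used for the acoustic equation by Nachman \cite{Nach}.

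\subsection{Main theorems and key ideas}

\begin{theorem}\label{thm:one}
Let two media satisfy $\lambda_j,\mu_j\in H^s(\Omega)$ for some $s>3/2$. If $\Lambda_1^\omega=\Lambda_2^\omega$ for one $\omega\ge0$, then
\[
\lambda_1=\lambda_2,\qquad\mu_1=\mu_2\quad\text{in }\Omega .
\]
If $\omega>0$, then also $\rho_1=\rho_2$ almost everywhere.
\end{theorem}

\begin{theorem}\label{thm:two}
Let two media satisfy $\mu_j\in C(\overline\Omega)\cap H^s(\Omega)$ and $\rho_j\in H^{s-1}(\Omega)$ for some $s>1$. If their Dirichlet-to-Neumann maps agree at two different frequencies $\omega,\omega'\ge0$, then
\[
\frac{\mu_1}{\rho_1}=\frac{\mu_2}{\rho_2},\qquad
\frac{\lambda_1+2\mu_1}{\rho_1}=\frac{\lambda_2+2\mu_2}{\rho_2}
\quad\text{almost everywhere in }\Omega.
\]
In particular, if $\rho_1=\rho_2$, then $\lambda_1=\lambda_2$ and $\mu_1=\mu_2$.
\end{theorem}

\begin{remark}
Neither theorem assumes smallness or knowledge of boundary values. The exponent $3/2$ is the one for which $\dot H^s(\R^3)$ is invariant under dilations. Theorem~\ref{thm:one} allows cusps $|x-x_0|^\gamma$ with any $\gamma>0$. In Theorem~\ref{thm:two}, $\lambda$ has no regularity, $\rho$ may be piecewise smooth, and $\nabla\mu$ need not belong to $L^3$. We do not settle the one-frequency problem for $1<s\le3/2$, and we prove no counterexample showing that either exponent is optimal.
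\end{remark}

\begin{remark}
After conjugation by $e^{\tau e\cdot x}$, the characteristic set of the Laplacian is a circle of length $2\pi\tau$, which carries about $\tau$ independent modes. We treat all these modes at once and disregard errors of rank $o(\tau)$. Schatten estimates then replace the conjugated system by a family of $\bar\partial$-systems on planes as soon as $s>1$ (Proposition~\ref{prop:cgo}).

For Theorem~\ref{thm:one}, the relative transport cannot be differentiated in the null direction. Its failure to be holomorphic is, however, a pairing of one derivative of a frame with another frame. Half a derivative with respect to the plane therefore suffices (Theorem~\ref{thm:holo}).

For Theorem~\ref{thm:two}, a change of frequency multiplies the pressure amplitudes, to first order and in a suitable gauge, by a scalar (Lemma~\ref{lem:lift}(iv)). This gives ordinary Radon transforms of the squared slownesses.
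\end{remark}

\subsection{Organization of the proof and notation}

Section~\ref{sec:red} gives the reduction and the planar systems. Section~\ref{sec:cgo} constructs the complex geometrical optics (CGO) solutions. Section~\ref{sec:mom} derives the relative transport and proves that it is holomorphic. Section~\ref{sec:rig} proves its rigidity, and Section~\ref{sec:main} proves both theorems. Appendix~\ref{app:op} contains the operator estimates, and Appendix~\ref{app:bd} the boundary determination.

Dot products and transposes are complex bilinear, and $B_R=B(0,R)$. A normalized null direction is $\theta=e_1+ie_2$, with $e_1,e_2$ real and orthonormal. We put $\nu=e_1\times e_2$, $z=\theta\cdot x$ and $D=\theta\cdot\nabla$. The \emph{leaves} are the planes $\Pi=\{\nu\cdot x=t\}$. On a leaf, $z$ is a complex coordinate and $D=2\partial_{\bar z}$. Almost every leaf means almost every $(\theta,t)$. Planar equations are posed in a fixed large disk $\mathbb D$ centered at $z=0$.

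\section{Reduction of the elasticity operator}\label{sec:red}

\subsection{Material variables and common extension}

Set
\begin{gather*}
\kappa=\frac{\lambda+\mu}{\lambda+2\mu},\qquad \ell=\log\mu,\qquad m=\nabla\ell,\qquad c=\mu^{-1/2},\\
n_S=\frac\rho\mu,\qquad n_P=\frac{\rho}{\lambda+2\mu}=(1-\kappa)n_S .
\end{gather*}
The values of $\kappa$ lie in a compact subset of $(0,1)$. After a dilation, $\overline\Omega\subset B_1$. We may assume $s<2$. The next lemma is proved in Appendix~\ref{app:bd}.

\begin{lemma}\label{lem:ext}
Under the hypotheses of either theorem, the two triples have bounded extensions to $\R^3$ that agree outside $\Omega$. They equal a constant $(\lambda_*,1,0)$ outside a compact subset of $B_1$, and $\mu_j$, $3\lambda_j+2\mu_j$ keep positive lower bounds. For some $\delta\in(0,1/2)$, the functions $\ell_j$ are continuous and belong to $H^{1+\delta}(\R^3)$. In Theorem~\ref{thm:two}, $\rho_j\in H^\delta(\R^3)$. In Theorem~\ref{thm:one}, each of $\ell_j,\kappa_j$ has the form
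\begin{equation}\label{eq:glue}
f+f'1_\Omega,\qquad f,f'\in H^s_{\rm loc}(\R^3),\qquad f'|_{\partial\Omega}=0 .
\end{equation}
\end{lemma}

Until Section~\ref{sec:mom} we work with one extended medium. Fix $q\in(2,3)$ so close to $2$ that $H^{\delta/2}(\R^3)\subset L^q$ and, if $s>3/2$, $H^{s-3/2}(\R^2)\subset L^q$.

Choose a smooth compactly supported mollifier whose moments of orders one and two vanish. Let $\mu^{(n)},\rho^{(n)}$ be the regularizations at scale $2^{-n}$. Since $\mu^{(n)}\to\mu$ uniformly, $m^{(n)}=\nabla\log\mu^{(n)}$ is defined for large $n$. The functions $\log\mu^{(n)}$ are bounded in $H^{1+\delta}$, so interpolation gives, for some $\gamma>0$,
\begin{equation}\label{eq:rate}
\|m^{(n)}-m\|_{H^{\delta/2}}\lesssim2^{-n\gamma}.
\end{equation}
The mean of $\langle\xi\times\nu\rangle^{\delta-2}$ over $\nu\in S^2$ is $O(\langle\xi\rangle^{\delta-2})$. Hence
\[
\int\|f|_\Pi\|^2_{H^{\delta/2-1}(\Pi)}\,d\Pi\lesssim\|f\|_{H^{\delta/2-1}(\R^3)}^2 .
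\]
Thus on almost every leaf, $m\in L^q$, $\ell\in W^{1,q}$, and $\nabla m^{(n)}$ converges in $H^{\delta/2-1}$. We denote the limit by $\nabla m$. It is symmetric, $(\nabla m)\theta=Dm$, and it multiplies $H^1(\Pi)$ into $H^{-1}(\Pi)$. If $\rho\in H^\delta$, then \eqref{eq:rate} holds for $\rho$, and $\nabla\rho$ is defined on almost every leaf in the same way.

\subsection{Factorization}

For a vector field $g$ and a function $h$, put $U=g+2\nabla h$ and $Z=\Div g-m\cdot U$. Define
\begin{align}
\cG&=\Delta g+(m\cdot\nabla)g-(\nabla m)U-(1-2\kappa)Zm,\label{eq:G}\\
\cH&=\Delta h+m\cdot U+\kappa Z,\label{eq:H}\\
\cM(g,h)&=\bigl(n_Sg-\mu^{-1}h\nabla\rho+2n_Phm,\ n_Ph\bigr).\label{eq:M}
\end{align}

\begin{proposition}\label{prop:fac}
Let $\mu$ be smooth, $g\in H^1_{\rm loc}$, $h\in H^2_{\rm loc}$ and $u=g+\nabla h$. With $(F_1,F_2)=(\cG,\cH)+\omega^2\cM(g,h)$,
\[
(L+\omega^2\rho)u=\mu(F_1-2mF_2)+\nabla\bigl((\lambda+2\mu)F_2\bigr).
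\]
\end{proposition}

\begin{proof}
We have $\Div u=\cH+(1-\kappa)Z$ and $(\lambda+2\mu)(1-\kappa)=\mu$. The stress is therefore
\[
(\lambda+2\mu)\cH I+\mu\bigl(ZI+2\eps(u)-2(\Div u)I\bigr).
\]
The divergence of the second term, divided by $\mu$, is
\[
\nabla Z+\Delta g-\nabla\Div g+2\eps(u)m+(Z-2\Div u)m .
\]
Since $2\eps(u)m-\nabla(m\cdot U)=(m\cdot\nabla)g-(\nabla m)U$, this equals $\cG-2m\cH$. The frequency term follows from $\rho u=\rho g-h\nabla\rho+\nabla(\rho h)$.
\end{proof}

\subsection{The planar transport systems}

The \emph{physical transport system}, for $a\in\theta^\perp=\C\theta\oplus\C\nu$ and $p\in\C$, is
\begin{equation}\label{eq:phys}
2Da+(D\ell)a=-\theta\bigl(\kappa p+(1-\kappa)m\cdot a\bigr),\qquad
2Dp=-\kappa(D\ell)(p-m\cdot a).
\end{equation}
One of its coefficients belongs only to $L^{q/2}$. We call a system $Dy=\Gamma y$ on $\mathbb D$ \emph{graded} if $y=(y',y'')$ and
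\[
\Gamma=\begin{pmatrix}A&k\\V&A'\end{pmatrix},\qquad k\in L^\infty,\quad A,A'\in L^q,\quad V\in L^{q/2}.
\]
Put $\mathfrak X_\alpha=L^{1/\alpha}(\mathbb D)\times L^{1/(\alpha+1/q)}(\mathbb D)$. Solutions are taken in $\mathfrak X_0$. The equation then puts them locally in $W^{1,q}\times W^{1,q/2}$. Define
\[
C_Nf(z)=\frac1{2\pi}\int_{\mathbb D}\frac{e^{N\bar w(z-w)}}{z-w}f(w)\,dA(w),\qquad DC_Nf=f .
\]

\begin{lemma}\label{lem:graded}
Consider a graded system.
\begin{enumerate}
\item If $N$ is large in terms of the norms of the blocks, then $I-C_N\Gamma$ is invertible on $\mathfrak X_\alpha$ for $0\le\alpha\le1-2/q$, with uniform bounds. In particular, $Dy-\Gamma y=f$ has a solution for each $f\in L^q\times L^{q/2}$.
\item There is a matrix solution $Y=\left(\begin{smallmatrix}I&0\\ \Xi&I\end{smallmatrix}\right)\widehat Y$ with $\Xi\in L^q$ and $\widehat Y$ continuous and invertible. Every solution is $Y$ times a holomorphic vector. We call such a $Y$ a frame.
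\end{enumerate}
\end{lemma}

\begin{proof}
By H\"older's inequality, $\Gamma$ maps $\mathfrak X_\alpha$ to $\mathfrak X_{\alpha+1/q}$. After conjugation by $e^{-N|z|^2/2}$, the kernel of $C_N$ is bounded by $e^{-N|z-w|^2/2}|z-w|^{-1}$. The $L^{q'}$ norm of this function tends to zero because $q'<2$. Young's inequality and a Neumann series give (i).

For (ii), suppose that $V\in L^r$ with $q/2\le r<2$, and let $\Xi=C_0V$. Replacing $y''$ by $y''-\Xi y'$ preserves the graded form and replaces $V$ by $A'\Xi-\Xi A-\Xi k\Xi$. This lowers $1/r$ by $1/2-1/q$, with an arbitrarily small loss if $r=2$ is met. Once $r>2$, the next $\Xi$ is bounded. After finitely many steps all coefficients belong to $L^q$. Extend them by zero. The resulting system has continuous invertible solutions on small disks, by contraction, and these differ by holomorphic matrices. Holomorphic vector bundles on a disk are trivial, which gives $\widehat Y$.
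\end{proof}

The system \eqref{eq:phys} is graded, with $y'=a$ and $y''=p$. For each solution, $\beta=\sqrt\mu\,\nu\cdot a$ is holomorphic. Solutions with $\beta=0$ have $a=h\theta$ and are called \emph{pressure solutions}. They form a graded system for $(h,p)$ with trace $-D\ell$, while the full system has trace $-\frac32D\ell$. Hence
\begin{equation}\label{eq:det}
\mu(h\tilde p-\tilde hp)\quad\text{and}\quad\mu^{3/2}\det Y\quad\text{are holomorphic}
\end{equation}
for any two pressure solutions and any frame. By Lemma~\ref{lem:graded}, there is a frame whose columns have $\beta=0,0,1$.

The limit of \eqref{eq:G}--\eqref{eq:H} will be the \emph{potential transport system} $\cG_\infty=\cH_\infty=0$. Given $\beta\in\{0,1\}$, $g\in L^2(\Pi)^3$ and $h\in H^1(\Pi)$, put
\[
g_0=\beta c\nu,\qquad U=g_0+2h\theta,\qquad Z=\theta\cdot g-\tfrac12m\cdot g_0-m\cdot U,
\]
and define
\begin{equation}\label{eq:pot}
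\begin{aligned}
\cG_\infty&=2Dg+(D\ell)g-(\nabla m)U-(1-2\kappa)Zm+\bigl(\omega^2n_S-\tfrac12\Div m-\tfrac14|m|^2\bigr)g_0,\\
\cH_\infty&=2Dh+m\cdot U+\kappa Z .
\end{aligned}
\end{equation}
For $\beta=0$ we write $T_\infty(g,h)=(\cG_\infty,\cH_\infty)$. The \emph{physical amplitude} of $(g,h)$ is
\[
a=g_0+h\theta,\qquad p=Z+m\cdot a=\theta\cdot g-\tfrac12m\cdot U .
\]

\begin{lemma}\label{lem:lift}
On almost every leaf, the following hold in the interior of $\mathbb D$.
\begin{enumerate}
\item The equation $T_\infty(g,h)=F$ is solvable in $L^2\times H^1$ for each $F\in H^{-1}\times L^2$.
\item Each solution of \eqref{eq:phys} with $\beta\in\{0,1\}$ is the physical amplitude of a solution of \eqref{eq:pot}.
\item Let $Y$ be a frame of \eqref{eq:phys} and $\varrho$ a holomorphic row. There is a solution of $T_\infty(g,h)=0$ for which the functional $(a,p)\mapsto\mu((g-hm)\cdot a-hp)$ equals $\varrho Y^{-1}$.
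\item Let $\rho\in H^\delta$, $T_\infty(g,h)=0$ and $2D\varphi=-\frac12(n_S+n_P)$. Then $T_\infty(\dot g,\dot h)+\cM(g,h)=0$ has a solution with
\[
\dot h=\varphi h,\qquad\theta\cdot\dot g=\varphi\,\theta\cdot g+\tfrac12n_Sh .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\sqrt\mu$ multiplies $H^{\pm1}(\Pi)$, so $2D+D\ell=2cD\sqrt\mu$ maps $L^2$ locally onto $H^{-1}$. Adding $g^\perp\in\theta^\perp$ to $g$ only adds $(2D+D\ell)g^\perp$ to $\cG_\infty$. In (ii) and (iv) it therefore suffices to check the scalar equation and the dot product of the vector equation with $\theta$.

(i) Put $\tilde g=g-hm$. The terms containing $Dm$ cancel, and the system is graded with $y'=h$, $y''=\tilde g$. First solve $(2D+D\ell)\tilde g=F_1$ and then $2Dh=F_2-\kappa\,\theta\cdot\tilde g$. For some $q_1>2$, the errors in the scalar and vector equations lie in $L^{q_1}$ and $L^{q_1/2}$. Lemma~\ref{lem:graded}(i) removes them.

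(ii) Write $a=g_0+h\theta$ and choose $\theta\cdot g=p+\frac12m\cdot U$. Then $Z=p-m\cdot a$. Since $(2D+D\ell)g_0=0$, the first equation of \eqref{eq:phys} says that $\cH_\infty=0$. The product rule gives
\[
\theta\cdot\cG_\infty=2Dp+\kappa ZD\ell+(D\ell)\cH_\infty ,
\]
which vanishes by the second equation.

(iii) The prescription defines $h\in W^{1,q}$, and defines $\tilde g\in W^{1,q/2}$ modulo $\C\theta$. For each solution of \eqref{eq:phys}, the product rule gives
\[
2D\bigl[\mu(\tilde g\cdot a-hp)\bigr]=\mu\bigl[a\cdot\cG_\infty-(p+m\cdot a)\cH_\infty\bigr].
\]
The left side vanishes on the columns of $Y$. Hence $\cH_\infty=0$ and $\cG_\infty\in\C\theta$. Adding a multiple of $\theta$ to $g$ removes $\cG_\infty$ and leaves the functional unchanged.

(iv) The value of $Z$ for $(\dot g,\dot h)$ is $\varphi Z+\frac12n_Sh$. The scalar equation reduces to
\[
\bigl(2D\varphi+\tfrac12\kappa n_S+n_P\bigr)h=0,
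\]
which holds because $n_P=(1-\kappa)n_S$. In the vector equation use
\[
\mu^{-1}hD\rho=D(n_Sh)-n_SDh+n_ShD\ell .
\]
Its dot product with $\theta$ then reduces to
\[
n_S\bigl(Dh+(1-\kappa)hD\ell+\tfrac12\kappa\,\theta\cdot g\bigr)=\tfrac12n_S\cH_\infty(g,h)=0.\qedhere
\]
\end{proof}

The planar operators above form measurable fields of bounded operators between separable Hilbert spaces. Their least-norm solutions and kernel projections are therefore measurable in the leaf. Projecting a countable dense set gives countably many measurable solutions that are dense on almost every leaf. A continuous identity proved for measurable solutions thus holds, on almost every leaf, for all solutions.

\section{Physical CGO solutions modulo small rank}\label{sec:cgo}

\subsection{Operator sequences and their symbols}

Fix $e\in S^2$ and a sequence $\tau\to\infty$. Let
\[
\nabla_\tau=\nabla+\tau e,\qquad\Sigma=\{\eta\in e^\perp:|\eta|=\tau\},\qquad
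\sd=1+\dist(\cdot,\Sigma),\qquad\sj=1+\tau^{-1}\dist(\cdot,\Sigma).
\]
The operators $\Div_\tau$ and $\Delta_\tau$ are formed from $\nabla_\tau$. The symbol of $\tau^{-1}\Delta_\tau$ has modulus comparable to $\sj\dist(\cdot,\Sigma)$. Let $H(\sw)$ have norm $\|\sw\hat u\|_2$, and put $X=H(\sd)$, $X^*=H(\sd^{-1})$.

A point $\eta\in\Sigma$ determines the null direction $\theta=e+i\eta/\tau$, whose normal $\nu$ is tangent to $\Sigma$. For fixed $\theta$ and $\xi$,
\begin{equation}\label{eq:limw}
\sd(\eta+\xi)\to1+|\theta\cdot\xi|,\qquad\sj(\eta+\xi)\to1 .
\end{equation}
We associate to $H(\sd^k\sj^l)$ the leaf space $H^k(\Pi)$.

For a bounded operator $A$ between Hilbert spaces, let $s_n(A)$ be its distance from the operators of rank at most $n$. For a sequence $A=(A_\tau)$ put
\[
\tn A=\inf\{\epsilon>0:\limsup_\tau s_{\epsilon\tau}(A_\tau)\le\epsilon\}.
\]
We call $A$ \emph{negligible} if $\tn A=0$, and \emph{tight} if $\limsup_\tau s_{\epsilon\tau}(A_\tau)<\infty$ for every $\epsilon>0$. The following facts come directly from the definitions.
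\begin{itemize}[itemsep=0pt]
\item The function $\tn\cdot$ satisfies the triangle inequality.
\item Sums, products and $\tn\cdot$-limits of tight sequences are tight. Multiplication is jointly continuous on tight sequences.
\item A sequence of rank $o(\tau)$ is negligible, whatever its norm.
\item A Schatten bound $\|A_\tau\|_{S^r}^r\le C\tau$ gives $s_{\epsilon\tau}(A_\tau)\le(C/\epsilon)^{1/r}$.
\end{itemize}

For an amplitude $y(x,\theta)$ define
\[
\Op(y)f(x)=\int_\Sigma e^{ix\cdot\eta}y(x,\theta)f(\eta)\,d\eta,\qquad f\in L^2(\Sigma).
\]
A \emph{symbol} is a measurable family $y(\Pi)$ in the relevant leaf space that vanishes for large $|t|$. No integrability over the leaves is required. Let $\tn y$ be the infimum of those $\epsilon$ for which $\|y(\Pi)\|\le\epsilon$ outside a set of leaves of measure $\epsilon$.

A sequence $\mathbf y:L^2(\Sigma)\to H(\sw)$ \emph{has symbol} $y$ if there are $y_n\in C_c^\infty$ with $\tn{y_n-y}\to0$ and $\tn{\mathbf y-\Op(y_n)}\to0$. For the opposite vector $-e$ we use $e^{-ix\cdot\eta}$ in place of $e^{ix\cdot\eta}$. The point $\eta$ then corresponds to $-\theta$ and to the same leaves.

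\begin{lemma}\label{lem:szego}
Every symbol $y$ is the symbol of a tight sequence $\mathbf y$, and $\tn{\mathbf y}$ is comparable to $\tn y$. Suppose that $\mathbf y,\mathbf y'$ take values in $L^2$ and have symbols $y,y'$ for $e$ and $-e$. If $\mathbf y'^T\mathbf y$ is negligible, then $\int_\Pi y\cdot y'\,dA=0$ on almost every leaf with $\operatorname{Re}\theta=e$.
\end{lemma}

A tight sequence $A$ \emph{has symbol} $A_\infty$, a measurable field of bounded leaf operators, if $A\Op(y)$ has symbol $A_\infty y$ for each $y\in C_c^\infty$. By continuity, $A\mathbf y$ then has symbol $A_\infty y$ whenever $\mathbf y$ has symbol $y$. Hence symbols multiply.

We say that $A$ is of \emph{compact type} if it is a $\tn\cdot$-limit of finite sums $\sum\Op(\phi_i)A_i$, with $\phi_i\in C_c^\infty$ and $A_i$ tight. This property is preserved by composition on the right with a tight sequence.

For $2^k\le\tau<2^{k+1}$, write $\mu^\sharp=\mu^{(k)}$ and $m^\sharp=m^{(k)}$. Let $L_E$ be the conjugate by $e^{\tau e\cdot x}$ of the operator $\Div(2(\mu-\mu^\sharp)\eps(\cdot))$.

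\begin{lemma}\label{lem:mult}
For almost every $e$ there is a sequence $\tau\to\infty$ for which the following hold, both for $e$ and for $-e$.
\begin{enumerate}
\item The maps $\tau^{-1}\nabla_\tau:H(\sj\sw)\to H(\sw)$, $\tau^{-1}\Delta_\tau:H(\sd\sj\sw)\to H(\sw)$ and $\tau^{-1}:H(\sj)\to X$ are uniformly bounded, with symbols $\theta$, $2D$ and $0$. Bounded functions on $L^2$, and smooth cutoffs on $H(\sw)$, are their own symbols.
\item Let $f_\tau$ be supported in a fixed ball and bounded in $L^q$, with $\|f_\tau\|_\infty=O(\tau)$. Multiplication by $f_\tau$ is tight from $X$ to $L^2$ and from $L^2$ to $X^*$. If $f_\tau\to f$ in $L^q$, it is of compact type with symbol $f$. It is negligible if $f=0$.
\item Each real power of $\mu^\sharp$ is tight on $X$ and on $X^*$. Its symbol is the same power of $\mu$.
\item As maps from $X$ to $X^*$, $\nabla m^\sharp$ is of compact type with symbol $\nabla m$, while $L_E$ and $\tau^{-1}\nabla\rho$ are negligible. If $\rho\in H^\delta$, then $\nabla\rho$ is tight and is its own symbol.
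\end{enumerate}
\end{lemma}

Both lemmas are proved in Appendix~\ref{app:op}. We fix $e$ and a sequence that serve for both media. Conclusions for almost every leaf with $\operatorname{Re}\theta=e$ extend to almost every leaf by Fubini's theorem.

\subsection{The conjugated system and its right inverse}

Apply Proposition~\ref{prop:fac} to the coefficients $(\lambda,\mu^\sharp,\rho)$ and the potentials
\[
e^{\tau e\cdot x}\bigl(c^\sharp w+\tau^{-1}g,\ \tau^{-1}h\bigr),\qquad c^\sharp=(\mu^\sharp)^{-1/2}.
\]
The conjugated displacement is
\begin{equation}\label{eq:u}
u=c^\sharp w+\tau^{-1}(g+\nabla_\tau h).
\end{equation}
Add $(\mu^\sharp)^{-1}L_Eu$ to the vector equation, which restores the true modulus $\mu$. The resulting system has the form
\begin{equation}\label{eq:sys}
(c^\sharp\Delta_\tau w,0)+S_\omega w+T_\omega(g,h)=0 .
\end{equation}
If it holds in $B_4$, then $e^{\tau e\cdot x}u$ solves \eqref{eq:lame} there.

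The operator $S_\omega$ contains derivatives of $w$ only through $\Div_\tau w$ and $L_E$. Indeed, for smooth $\mu$,
\[
(\Delta+m\cdot\nabla)(cw)=c\Delta w-\bigl(\tfrac12\Div m+\tfrac14|m|^2\bigr)cw,\qquad
\Div(cw)=c\Div w-\tfrac12cm\cdot w .
\]
Let
\[
\mathcal Y=H(\sj)^3\times H(\sd\sj),\qquad\mathcal Z=(X^*)^3\times L^2 .
\]
By Lemma~\ref{lem:mult}, $T_\omega:\mathcal Y\to\mathcal Z$ is tight with symbol $T_\infty$. It equals $T^0+K$, where
\[
T^0(g,h)=\tau^{-1}\bigl(\Delta_\tau g,\ \Delta_\tau h+\kappa\Div_\tau g\bigr)
\]
and $K$ is of compact type. To see this, note that $U$ is bounded in $X$ and $Z$ is tight in $L^2$. Each remaining term of \eqref{eq:G}--\eqref{eq:H} is then a tight map followed by a multiplier from Lemma~\ref{lem:mult}(ii) or (iv). The term $\omega^2\tau^{-1}\cM$, the term with $L_E$, and the change of $\kappa$ caused by smoothing $\mu$ are negligible. In the same way, $S_\omega w$ is tight in $\mathcal Z$ if $w$ is tight in $X$ and $\Div_\tau w$ is tight in $L^2$.

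Let $E_\tau$ be the Fourier multiplier inverse to $\tau^{-1}\Delta_\tau$. The integral of the modulus of its symbol over a unit ball is $O((\sd\sj)^{-1})$. Schur's test therefore shows that
\begin{equation}\label{eq:free}
\chi_1E_\tau\chi_0:H(\sw)\to H(\sd\sj\sw)\quad\text{is uniformly bounded for }\chi_0,\chi_1\in C_c^\infty .
\end{equation}
Let $\mathsf r$ be the quotient map from $\mathcal Z$ to the Hilbert space of its restrictions to $B_4$.

\begin{lemma}\label{lem:inv}
There is a tight sequence $R$ such that $\mathsf rT_\omega R-I$ has rank $o(\tau)$.
\end{lemma}

\begin{proof}
Put $A=\mathsf rT_\omega$. Since $T^0$ is triangular, \eqref{eq:free} gives a uniformly bounded right inverse $R^0$ of $\mathsf rT^0$. Given $\epsilon\in(0,1/2)$, approximate $K$ by a sum $\sum\Op(\phi_i)A_i$. By Lemma~\ref{lem:lift}(i), there are compactly supported symbols $y_i$ with $T_\infty y_i=\phi_i$ in $B_5$. Let $\mathbf y_i$ have symbol $y_i$. Then $A\mathbf y_i-\mathsf r\Op(\phi_i)$ is negligible. If the approximation is close enough, the tight sequence
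\[
R_\epsilon=R^0-\sum\mathbf y_iA_iR^0
\]
satisfies $\tn{AR_\epsilon-I}<\epsilon$.

Take adjoints and discard the finite-rank parts of $R_\epsilon$ and $AR_\epsilon-I$. For large $\tau$, this gives $\|A^*f\|\ge c_\epsilon\|f\|$ on a subspace of codimension at most $2\epsilon\tau$, with $c_\epsilon>0$. So the spectral projection of $AA^*$ on $[0,c_\epsilon^2)$ has rank at most $2\epsilon\tau$. As $\epsilon$ is arbitrary,
\[
R=A^*(AA^*)^{-1}1_{[1/\tau,\infty)}(AA^*)
\]
has both required properties.
\end{proof}

From now on, a sequence \emph{solves} an equation if the error has rank $o(\tau)$. It then produces exact solutions from all inputs in a subspace of $L^2(\Sigma)$ of codimension $o(\tau)$.

\begin{proposition}\label{prop:cgo}
Let $F$ be a tight sequence with values in $\mathcal Z$. Then $T_\omega\mathbf y+F=0$ has a tight solution in $B_4$. If $F$ has symbol $f$ and $T_\infty y+f=0$ in $B_5$, the solution can be chosen with symbol $y$.

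In particular, let a symbol $(g,h)$ solve \eqref{eq:pot} in $B_5$, with physical amplitude $(a,p)$. Then it is the symbol of a solution of \eqref{eq:sys} in $B_4$. In $B_4$, the displacement \eqref{eq:u} has symbol $a$, and $\Div_\tau u$ has symbol $(1-\kappa)(p-m\cdot a)$.
\end{proposition}

\begin{proof}
Put $\mathbf y=\mathbf y_0-R\,\mathsf r(T_\omega\mathbf y_0+F)$. For the first assertion take $\mathbf y_0=0$. For the second take $\mathbf y_0$ with symbol $y$; the correction is then negligible.

For the last assertions take $w=\beta\Op(\chi_1\nu)$, where $\chi_1=1$ on $B_5$. In that ball, $\Delta_\tau w=0$ and $\Div_\tau w=0$ exactly. By Lemma~\ref{lem:mult}, the symbol of $S_\omega w$ consists there of the terms of \eqref{eq:pot} containing $g_0$. Take $F=S_\omega w$. The symbol of $\Div_\tau u$ is $\cH_\infty+(1-\kappa)Z$.
\end{proof}

\section{Matrix moments and relative transport}\label{sec:mom}

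\subsection{The Betti identity}

Fix $\chi\in C_c^\infty(B_3)$ equal to one on $B_2$. Let $\mathbf y$ solve \eqref{eq:sys} in $B_4$ for medium $2$ and the vector $e$, with $w=0$. Let $v$ be the displacement of a solution for medium $1$ and the vector $-e$. Write $(\mathbf F_1,\mathbf F_2)=[T_\omega,\chi]\mathbf y$, and define
\[
\cP(\mathbf y,v)=v^T\mathbf F_1-(\lambda_*+2)(\Div_{-\tau}v)^T\mathbf F_2 .
\]
This operator on $L^2(\Sigma)$ is bilinear in $(\mathbf y,v)$. It involves only $\operatorname{supp}\nabla\chi$, where the coefficients are constant and $\rho=0$. In particular its definition does not depend on $\omega$.

\begin{proposition}\label{prop:betti}
If $\Lambda_1^\omega=\Lambda_2^\omega$, then $\cP(\mathbf y,v)$ has rank $o(\tau)$. On almost every leaf,
\begin{equation}\label{eq:mom}
\int_\Pi(D\chi)(g\cdot a-hp)\,dA=0
\end{equation}
whenever $T_\infty(g,h)=0$ for medium $2$ and $(a,p)$ solves \eqref{eq:phys} for medium $1$ with $\beta\in\{0,1\}$.
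\end{proposition}

\begin{proof}
Take inputs for which both solutions are exact. Equality of the boundary maps lets us change $v$ inside $\Omega$ into a solution for medium $2$. Test its equation with the displacement whose potentials are $\chi\mathbf y$. By Proposition~\ref{prop:fac}, the conjugated elasticity operator sends that displacement to $\mathbf F_1+(\lambda_*+2)\nabla_\tau\mathbf F_2$. This distribution is supported outside $\overline\Omega$. Hence the bilinear form of $\cP(\mathbf y,v)$ vanishes on these inputs, which proves the rank assertion.

The system \eqref{eq:phys} is unchanged by $\theta\mapsto-\theta$. Lemma~\ref{lem:lift}(ii) and Proposition~\ref{prop:cgo} therefore realize both sets of amplitudes. The symbol of $(\mathbf F_1,\mathbf F_2)$ in $L^2$ is $2(D\chi)(g,h)$. On its support, $(\lambda_*+2)(1-\kappa)=1$ and $m=0$. Lemma~\ref{lem:szego} gives \eqref{eq:mom}.
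\end{proof}

\begin{proposition}\label{prop:rel}
On almost every leaf, the two systems \eqref{eq:phys} have frames $Y_1,Y_2$ that agree for $|z|>1$.
\end{proposition}

\begin{proof}
We may assume $|t|<1$. Choose frames so that the columns of $Y_1$ have $\beta=0,0,1$. The matrix $M=Y_2^{-1}Y_1$ is holomorphic for $|z|>1$. By Lemma~\ref{lem:lift}(iii) and \eqref{eq:mom},
\[
\int_\Pi(D\chi)z^nM\,dA=0\qquad(n\ge0).
\]
So the negative Laurent coefficients of $M$ vanish, and $M$ extends holomorphically to $\mathbb D$. By \eqref{eq:det}, its determinant is a quotient of holomorphic functions without zeros. Replace $Y_2$ by $Y_2M$.
\end{proof}

The \emph{relative transport} $G=Y_2Y_1^{-1}$ does not depend on the choice of such frames. It is an automorphism of $\theta^\perp\oplus\C$ that depends only on $x$ and the line $\C\theta$. It maps solutions for medium $1$ to solutions for medium $2$.

\subsection{Holomorphic dependence on the null direction}

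In this subsection and in Section~\ref{sec:rig}, the hypotheses are those of Theorem~\ref{thm:one}. The null lines form a Riemann sphere. Let $\zeta$ be a local coordinate on it, and use a holomorphic representative $\theta(\zeta)$ and a holomorphic basis of $\theta(\zeta)^\perp$. Leaves have parameters $\Pi=(\zeta,t)$ and are identified with $\C$ by the normalized coordinate $z$.

Let $\ell_j^\epsilon,\kappa_j^\epsilon$ be convolutions with a nonnegative mollifier at scale $\epsilon\ge0$, and let $m_j^\epsilon=\nabla\ell_j^\epsilon$. We measure the distance between two sets of leaf coefficients by
\begin{equation}\label{eq:dist}
\mathfrak d=\sum_j\bigl(\|m_j-\tilde m_j\|_{L^{q'}(\mathbb D)}+\|\kappa_j-\tilde\kappa_j\|_{L^\infty(\mathbb D)}+\|\ell_j-\tilde\ell_j\|_{L^\infty(\mathbb D)}\bigr).
\end{equation}
The exponent $q'<2$ is what accommodates the possible jump of $m_j$ across $\partial\Omega$.

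\begin{lemma}\label{lem:besov}
The norms $\|m_j^\epsilon\|_{L^q(\Pi)}$ are bounded uniformly in $\Pi$ and $\epsilon$. The coefficients are $\mathfrak d$-continuous at $(\Pi,\epsilon)=(\Pi_0,0)$ if $\Pi_0\cap\partial\Omega$ has zero area. There is $\sigma>1/2$ such that, on compact parameter sets and uniformly in $\epsilon$,
\begin{equation}\label{eq:besov}
\int\mathfrak d(\Pi+b,\Pi)^2\,d\Pi\lesssim|b|^{2\sigma}\quad\text{for small increments }b .
\end{equation}
\end{lemma}

\begin{proof}
Convolutions are averages of translates,/so it is enough to treat $\epsilon=0$. By \eqref{eq:glue}, $m_j=\nabla f+1_\Omega\nabla f'$. The trace theorem gives the uniform bound. It also gives continuity, since $1_\Omega|_\Pi\to1_\Omega|_{\Pi_0}$ almost everywhere.

For fixed $\zeta$, the increment acts on $x$ by an affine map within $O(|b|)$ of the identity. On bounded sets it changes $\nabla f$ and $\nabla f'$ by $O(|b|^{s-1})$ in $L^2$. It changes $1_\Omega$ only in a $C|b|$-neighborhood $N$ of $\partial\Omega$. The trace theorem on Lipschitz graphs gives
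\[
\|\nabla f'\|_{L^2(N)}^2\lesssim|b|,\qquad\|1_N\|_{\dot H^{-1}(\R^3)}\lesssim|b| .
\]
By the Plancherel formula for the Radon transform, the second bound gives $\int|N\cap\Pi|^2d\Pi\lesssim|b|^2$. So the leaves with $|N\cap\Pi|>|b|^{1/4}$ have measure $O(|b|^{3/2})$. On these we use the uniform $L^q$ bound. On the others,
\[
\|1_N\nabla f'\|_{L^{q'}(\Pi)}^2\le|b|^{(2/q'-1)/4}\|1_N\nabla f'\|^2_{L^2(\Pi)} .
\]
This proves the estimate for $m_j$.

Because $f'=0$ on $\partial\Omega$, the oscillation of $f'1_\Omega$ on a ball is at most twice that of $f'$. It remains to show, for $f\in H^s(\R^3)$ and each fixed direction, that
\[
\Bigl\|\sup_{x\in\Pi}\operatorname*{osc}_{B(x,r)}f\Bigr\|_{L^2(dt)}\lesssim r^{s-1}.
\]
Let $f_k$ be the Littlewood--Paley piece at frequency $2^k$. Bernstein's inequality on leaves and the Sobolev inequality in $t$ give
\[
\Bigl\|\sup_{|\nu\cdot x-t|\le r}|f_k(x)|\Bigr\|_{L^2(dt)}\lesssim(1+2^kr)^{1/2}2^{k(1-s)} .
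\]
Apply this to $f_k$ when $2^kr>1$, and to $r\nabla f_k$ otherwise. Both sums are $O(r^{s-1})$, since $3/2<s<2$.
\end{proof}

\begin{theorem}\label{thm:holo}
For almost every $x$, the map $\zeta\mapsto G(x,\zeta)$ agrees almost everywhere with a holomorphic endomorphism of $\theta^\perp\oplus\C$ on the whole sphere.
\end{theorem}

\begin{proof}
Fix $\Pi_0$ such that $\Pi_0\cap\partial\Omega$ has zero area. Choose frames $Y_{j,0}$ on $\Pi_0$, for the coefficient matrices $\Gamma_{j,0}$. The matrices $H_j=(I-C_N\Gamma_{j,0})Y_{j,0}$ are holomorphic in $z$. For leaves near $\Pi_0$ and small $\epsilon\ge0$, set
\[
Y_j^\epsilon=(I-C_N\Gamma_j^\epsilon)^{-1}H_j ,
\]
where $\Gamma_j^\epsilon$ is the matrix of \eqref{eq:phys} for $\ell_j^\epsilon,\kappa_j^\epsilon$. One value of $N$ serves for all leaves. These solutions are bounded in $\mathfrak X_0$. For $\epsilon>0$ they are smooth in $z$ and in the leaf parameters.

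Apply the difference of two coefficient matrices to a bounded element of $\mathfrak X_0$. The result has norm $O(\mathfrak d+|\Pi-\tilde\Pi|)$ in $L^{q'}\times L^1$. By Lemma~\ref{lem:graded}(i) with $\alpha=1-2/q$, the solutions differ by the same amount in $\mathfrak X_{1-2/q}$. Together with \eqref{eq:det} and Hurwitz's theorem, this keeps $\det Y_j^\epsilon$ away from zero on a slightly smaller disk, for $(\Pi,\epsilon)$ near $(\Pi_0,0)$.

Each cofactor of $Y_j^\epsilon$ is a sum of products containing at most one factor from the $p$-row. H\"older's inequality and \eqref{eq:besov} therefore give, uniformly in $\epsilon$,
\begin{equation}\label{eq:W}
\sup_\Pi\|W^\epsilon(\Pi)\|_{L^1}\lesssim1,\qquad
\int\|W^\epsilon(\Pi+b)-W^\epsilon(\Pi)\|_{L^1}^2\,d\Pi\lesssim|b|^{2\sigma},
\end{equation}
where $W^\epsilon=Y_2^\epsilon\otimes(Y_1^\epsilon)^{-1}$. For $|z|>1$ the systems have constant coefficients. Interior estimates then give \eqref{eq:W} for the frames and their inverses in every $C^k$ norm on compact annuli.

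Let $M^\epsilon$ be the Cauchy integral of $(Y_2^\epsilon)^{-1}Y_1^\epsilon$ over $|z|=4$, and put
\[
G^\epsilon=Y_2^\epsilon M^\epsilon(Y_1^\epsilon)^{-1}\qquad(|z|<4).
\]
By Proposition~\ref{prop:rel}, $G^0=G$ on almost every leaf. Hence $G^\epsilon\to G$ in $L^1_{\rm loc}$. On $\{1<|z|<4\}$, the functions $G^\epsilon-I$ tend to zero in $L^2_{\rm loc}$. They are also bounded in $H^{\sigma'}_{\rm loc}$, in all five real variables, for each $\sigma'<\min(\sigma,1)$. Consequently
\begin{equation}\label{eq:half}
G^\epsilon-I\to0\quad\text{in }H^{1/2}_{\rm loc}(\{1<|z|<4\}).
\end{equation}

Let $\partial_{\bar\zeta}$ denote differentiation at fixed $x$. For $\epsilon>0$ we have $DG^\epsilon=\Gamma_2^\epsilon G^\epsilon-G^\epsilon\Gamma_1^\epsilon$. Written with $\theta(\zeta)$, this equation has coefficients holomorphic in $\zeta$. So $\partial_{\bar\zeta}G^\epsilon$ solves it too, and
\[
(Y_2^\epsilon)^{-1}(\partial_{\bar\zeta}G^\epsilon)Y_1^\epsilon
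\]
is holomorphic in $z$. Express its values for $|z|<3/2$ by a smooth average of Cauchy integrals over circles in $2<|z|<3$.

Let $\psi$ be a matrix test function supported in $|z|<3/2$ and near $\Pi_0$. The representation gives
\[
\int\psi:\partial_{\bar\zeta}G^\epsilon=\int\Psi^\epsilon:\partial_{\bar\zeta}(G^\epsilon-I).
\]
Here $\Psi^\epsilon$ is supported in a fixed compact subset of $\{2<|z|<3\}$. Its entries are sums of products of entries of $Y_1^\epsilon$ and $(Y_2^\epsilon)^{-1}$ on that annulus with leaf integrals of $W^\epsilon$ against smooth functions. By \eqref{eq:W}, $\Psi^\epsilon$ is bounded in $H^{1/2}$. By \eqref{eq:half}, the right side tends to zero.

Thus $\partial_{\bar\zeta}G=0$ in distributions, over an open set of leaves that contains every such $\Pi_0$. Only countably many planes meet $\partial\Omega$ in positive area, and almost every $x$ lies on none of them. Cover the open set of pairs $(x,\zeta)$ by countably many product sets. Weyl's lemma in $\zeta$ completes the proof.
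\end{proof}

\section{Rigidity of the relative transport}\label{sec:rig}

\begin{theorem}\label{thm:rig}
Under the hypotheses of Theorem~\ref{thm:one}, $\kappa_1=\kappa_2$ and $\mu_1=\mu_2$.
\end{theorem}

\begin{proof}
Write $(a_2,p_2)=G(a_1,p_1)$, and put $r=\ell_2-\ell_1$ and $\alpha=e^{-r/2}$. The holomorphic functions $\sqrt{\mu_j}\,\nu\cdot a_j$ agree for $|z|>1$, hence everywhere. So $a_2-\alpha a_1=\phi(a_1,p_1)\theta$ for a linear functional $\phi$. By Theorem~\ref{thm:holo}, $\phi$ is holomorphic in $\theta$, and it is homogeneous of degree $-1$.

Parametrize the null cone by
\[
\theta=\bigl(\xi_1^2-\xi_2^2,\ i(\xi_1^2+\xi_2^2),\ 2\xi_1\xi_2\bigr),\qquad\xi\in\C^2\setminus\{0\}.
\]
The vectors $\partial_{\xi_1}\theta,\partial_{\xi_2}\theta$ form a basis of $\theta^\perp$. The functions $\phi(\partial_{\xi_i}\theta,0)$ and $\phi(0,1)$ are holomorphic on $\C^2\setminus\{0\}$ and homogeneous of degrees $-1$ and $-2$. They vanish by Hartogs' theorem. Hence $a_2=\alpha a_1$.

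The first equation of \eqref{eq:phys} now gives
\begin{equation}\label{eq:first}
\kappa_2p_2+(1-\kappa_2)m_2\cdot a_2=\alpha\bigl(\kappa_1p_1+(1-\kappa_1)m_1\cdot a_1\bigr).
\end{equation}
On pressure solutions, $G$ is thus triangular with determinant $\alpha^2\kappa_1/\kappa_2$. By \eqref{eq:det}, this determinant also equals $\mu_1/\mu_2=\alpha^2$. Therefore $\kappa_1=\kappa_2=:\kappa$.

Equation \eqref{eq:first} becomes $p_2=\alpha(p_1-k\cdot a_1)$, where $k=\kappa^{-1}(1-\kappa)\nabla r$. By Lemma~\ref{lem:graded}(ii), near any point of the leaf there is a pressure solution $a_1=h\theta$ with $h\ne0$. Hence $\theta\cdot k\in W^{1,q/2}_{\rm loc}(\Pi)$. Substitute the formula for $p_2$ into the second equation of \eqref{eq:phys}. The terms containing $p_1$ cancel, and division by $h$ leaves
\[
2D(\theta\cdot k)=\bigl(D\ell_2+(1-\kappa)D\ell_1\bigr)\theta\cdot k-(D\ell_2+\kappa D\ell_1)Dr .
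\]
For almost every $\theta$, this holds in distributions on $\R^3$. Five such tensors $\theta\otimes\theta$ span the trace-free symmetric matrices. Thus the trace-free part of $\eps(k)$ is a function, and
\begin{equation}\label{eq:ck}
|\tf\eps(k)|\le C(|m_1|+|m_2|)|k| .
\end{equation}
By \eqref{eq:glue}, $m_1,m_2,k\in L^3$. Since $\tf\eps$ is elliptic, $k\in W^{1,3/2}$.

The trace-free Korn inequality \cite{Res} states that, on a ball in $\R^3$, $\|\tf\eps(k)\|_{L^{3/2}}$ controls the $W^{1,3/2}$ distance from $k$ to the conformal Killing fields. These fields form a finite-dimensional space of polynomials. Suppose that $k$ vanishes on the concentric half of a ball $B$. The Sobolev inequality and \eqref{eq:ck} then give
\[
\|k\|_{L^3(B)}\le C\|\tf\eps(k)\|_{L^{3/2}(B)}\le C\bigl\||m_1|+|m_2|\bigr\|_{L^3(B)}\|k\|_{L^3(B)},
\]
with $C$ independent of the radius. Below a fixed radius this forces $k=0$ in $B$. Starting outside $B_1$ and following chains of such balls, we obtain $k=0$. Hence $r$ is constant, and it vanishes outside $\Omega$.
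\end{proof}

\section{Proofs of the main theorems}\label{sec:main}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
Theorem~\ref{thm:rig} gives $\mu_1=\mu_2=:\mu$ and $\lambda_1=\lambda_2$. Let $\omega>0$. Green's formula gives $\int(\rho_1-\rho_2)u\cdot v=0$ for solutions $u,v$ of the two media. Apply Proposition~\ref{prop:cgo} with $\beta=1$, for $e$ and for $-e$. The symbols have the form $c\nu+h\theta$ and $c\nu+h'\theta$, so their dot product is $\mu^{-1}$. By Lemma~\ref{lem:szego}, $(\rho_1-\rho_2)/\mu$ has integral zero over almost every plane. It therefore vanishes.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:two}]
Put $\varpi=\omega'^2-\omega^2\ne0$. Let $n_S^\sharp$ and $\cM^\sharp$ be formed with $\mu^\sharp$. Then
\[
(S_{\omega'}-S_\omega)w=\varpi(c^\sharp n_S^\sharp w,0),\qquad T_{\omega'}-T_\omega=\varpi\tau^{-1}\cM^\sharp .
\]
By Lemma~\ref{lem:mult}, $\cM^\sharp:\mathcal Y\to\mathcal Z$ is tight with symbol $\cM$.

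Let $(w,\mathbf y)$ be a solution at frequency $\omega$ from Proposition~\ref{prop:cgo}. Then $(w,\mathbf y)+\varpi\tau^{-1}(\dot w,\dot{\mathbf y})$ is a solution at frequency $\omega'$, provided that
\begin{equation}\label{eq:dot}
\tau^{-1}\Delta_\tau\dot w+n_S^\sharp w=0,\qquad
T_{\omega'}\dot{\mathbf y}+\cM^\sharp\mathbf y+S_{\omega'}\dot w=0\quad\text{in }B_4 .
\end{equation}
Take $\dot w=-\chi_1E_\tau(n_S^\sharp w)$, which is tight in $X$ by \eqref{eq:free}. The sequence
\[
\Div_\tau(n_S^\sharp w)=(\mu^\sharp)^{-1}(\nabla\rho-\rho m^\sharp)\cdot w
\]
is tight in $X^*$, so $\Div_\tau\dot w$ is tight in $L^2$. Proposition~\ref{prop:cgo} now gives a tight $\dot{\mathbf y}$. If $w=0$, then $\dot w=0$, and any solution of $T_\infty\dot y+\cM y=0$ can be prescribed as the symbol of $\dot{\mathbf y}$.

Make this construction for both solutions in Proposition~\ref{prop:betti}. The pairing has rank $o(\tau)$ at each frequency. Subtract the two pairings and multiply by $\tau/\varpi$, which preserves the rank bound. Since $\cP(\dot{\mathbf y},\dot v)$ is tight, we obtain that
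\begin{equation}\label{eq:der}
\cP(\dot{\mathbf y},v)+\cP(\mathbf y,\dot v)\quad\text{is negligible}.
\end{equation}
We use this twice.

\emph{Pressure solutions.} Take $\beta=0$ for $v$. Let $\mathbf y$ and $v$ correspond to pressure solutions $(h\theta,p)$ and $(\tilde h\theta,\tilde p)$ for media $2$ and $1$. Choose the symbols of the variations by Lemma~\ref{lem:lift}(iv), for $\theta$ and $-\theta$ respectively. The scalar factors satisfy
\[
2D\varphi_2=-\tfrac12(n_{S,2}+n_{P,2}),\qquad2D\varphi_1=\tfrac12(n_{S,1}+n_{P,1}).
\]
On $\operatorname{supp}\nabla\chi$ we have $\rho=0$ and $\theta\cdot g=p$. Thus \eqref{eq:der} and Lemma~\ref{lem:szego} give
\[
\int_\Pi(D\chi)(\varphi_1+\varphi_2)(p\tilde h-h\tilde p)\,dA=0
\]
on almost every leaf, for all pairs of pressure solutions. By Proposition~\ref{prop:rel}, the two media have the same pressure solutions for $|z|>1$. By \eqref{eq:det}, we can choose a pair with $p\tilde h-h\tilde p=1$ there. Integration by parts then gives
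\begin{equation}\label{eq:sum}
\int_\Pi(n_{S,1}+n_{P,1}-n_{S,2}-n_{P,2})\,dA=0 .
\end{equation}

\emph{Shear solutions.} Take $\beta=1$ for $v$. Give $\mathbf y$ the symbol $(c_2\nu,0)$, which solves $T_\infty y=0$. Give $\dot{\mathbf y}$ the symbol $(\varphi c_2\nu,0)$, where $2D\varphi=-n_{S,2}$. The symbol $a$ of $v$ has $\nu\cdot a=1$ on $\operatorname{supp}\nabla\chi$. So the first term of \eqref{eq:der} is a pairing of sequences with symbols, and its leaf integral is
\[
\int_\Pi2(D\chi)\varphi\,dA=\int_\Pi n_{S,2}\,dA .
\]

Up to a negligible sequence, the second term is $\dot v^T\Op(2(D\chi)\nu)$. On the support of this amplitude, $\dot v=\dot w+\tau^{-1}(\dot g+\nabla_{-\tau}\dot h)$. The part containing $(\dot g,\dot h)$ is negligible after an integration by parts, because $\theta\cdot\nu=0$. Also, $\Op(2(D\chi)\nu)$ differs negligibly from $\tau^{-1}\Delta_\tau\Op(\chi\nu)$. By \eqref{eq:dot}, the second term is therefore equivalent to $-(n_{S,1}^\sharp w)^T\Op(\chi\nu)$. Its leaf integral is $-\int_\Pi n_{S,1}\,dA$. Lemma~\ref{lem:szego} gives
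\begin{equation}\label{eq:shear}
\int_\Pi(n_{S,1}-n_{S,2})\,dA=0 .
\end{equation}

The identities \eqref{eq:sum} and \eqref{eq:shear} hold on almost every plane. The Radon transform is injective on $L^1(\R^3)$, so $n_{S,1}=n_{S,2}$ and $n_{P,1}=n_{P,2}$.
\end{proof}

\appendix

\section{Singular value estimates}\label{app:op}

\subsection{Proof of Lemma~\ref{lem:szego}}

Write $\eta=\tau\eta_0(\vartheta)$, where $\vartheta$ is the angle and $\eta_0'=\nu$. The Hilbert--Schmidt norm of $\Op(y)$, as a map into $L^2$, is given by
\begin{equation}\label{eq:HS}
\|\Op(y)\|_{S^2}^2=\tau\|y\|^2_{L^2(dx\,d\vartheta)} .
\end{equation}
For $y,y'\in C_c^\infty$, the operator $\Op(y')^*\Op(y)$ has the following kernel with respect to $d\vartheta$:
\[
\tau\int e^{i\tau x\cdot(\eta_0(\vartheta)-\eta_0(\vartheta'))}y(x,\vartheta)\cdot\overline{y'(x,\vartheta')}\,dx .
\]
Integration by parts bounds this by $C_N\tau(1+\tau|\vartheta-\vartheta'|)^{-N}$. Near the diagonal, replace the phase by $\tau(\vartheta-\vartheta')\,\nu\cdot x$, and evaluate both amplitudes at $\vartheta$. The kernel changes by $O((1+\tau|\vartheta-\vartheta'|)^{-N})$, so the operator changes by $O(\tau^{-1})$ in norm.

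What remains is the semiclassical operator on the circle with parameter $\tau^{-1}$ and symbol
\[
b(\vartheta,t)=2\pi\int_\Pi y\cdot\overline{y'}\,dA .
\]
For such an operator $B$, the product and trace formulas give
\[
\tau^{-1}\operatorname{tr}(B^*B)^n\to\frac1{2\pi}\iint|b|^{2n}\,d\vartheta\,dt\qquad(n\ge1).
\]
Hence, away from zero, the counting measure of its singular values divided by $\tau$ converges to the distribution of $|b|$ under $d\vartheta\,dt/2\pi$. So $\tn B$ is comparable to $\tn b$. Taking $y'=y$ shows that $\tn{\Op(y)}$ is comparable to $\tn y$.

A Fourier multiplier $\sw(\xi)$ acts on the amplitude as the multiplier $\sw(\eta+\xi)$. By \eqref{eq:limw}, dominated convergence and \eqref{eq:HS}, it may be replaced by its limit, with negligible error. This extends the comparison to $H(\sw)$.

Smooth compactly supported amplitudes are dense among symbols for convergence in measure. Given $y_n\to y$, take $\mathbf y=\Op(y_{n(\tau)})$, with $n(\tau)\to\infty$ sufficiently slowly. This sequence has symbol $y$. The remaining assertions follow by continuity. \qed

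\subsection{Proof of Lemma~\ref{lem:mult}}

Part (i) follows from the bounds for the weights, dominated convergence and \eqref{eq:HS}. Let $Q_N$ be the Fourier projection to $\{\dist(\cdot,\Sigma)\le N\}$.

\emph{Part (ii).} We use the Kato--Seiler--Simon inequality \cite[Theorem~4.1]{Sim},
\[
\|f(x)g(-i\nabla)\|_{S^r}\le C\|f\|_r\|g\|_r\qquad(r\ge2).
\]
For maps from $X$ to $L^2$, and $\|f\|_\infty=O(\tau)$, it gives
\begin{equation}\label{eq:KSS}
\|fQ_\tau\|_{S^q}^q\lesssim\tau\|f\|_q^q,\qquad
\|f(1-Q_\tau)\|_{S^4}^4\lesssim\tau^{-1}\|f\|_4^4\lesssim\tau^{3-q}\|f\|_q^q .
\end{equation}
This proves tightness and continuity with respect to the $L^q$ norm. Transposition gives the same for maps from $L^2$ to $X^*$. The corresponding leaf operators have norm $O(\|f\|_{L^q(\Pi)})$. So it suffices to prove that each $f\in C_c^\infty$ is of compact type.

Up to $O(1/N)$ in norm, the two maps equal $fQ_N$ and $\chi_0Q_Nf$, where $\chi_0f=f$. Write a frequency in the support of $Q_N$ as $\eta+\xi$, with $\eta\in\Sigma$, $\xi\perp\nu$ and $|\xi|\le N$. On the support of the left factor, replace $e^{ix\cdot\xi}$ by a Taylor polynomial in $\xi$. The result is a finite sum $\sum\Op(\phi_i)A_i$. Each $A_i$ is a moment of the Fourier transform over the normal disks, and is uniformly bounded into $L^2(\Sigma)$. The squared Hilbert--Schmidt norm of the error is an arbitrarily small multiple of $\tau$.

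\emph{Part (iii).} The norm of $X$ is equivalent to $\|v\|_2+\|\tau^{-1}\Delta_\tau v\|_{H(\sj^{-1})}$. For a power $f$ of $\mu^\sharp$,
\[
\Delta_\tau(fv)=f\Delta_\tau v+2\Div_\tau(v\nabla f)-v\Delta f .
\]
Since $|\nabla f|\lesssim\tau$, multiplication by $f$ is uniformly bounded on $H(\sj^{\pm1})$. Part (ii) applies to $\nabla f$ and to $\tau^{-1}\Delta f$. This proves tightness on $X$, and on $X^*$ by transposition. The symbol follows from \eqref{eq:HS}, since $f$ converges in $H^1_{\rm loc}$ and $\sd(\eta+\xi)\le1+|\xi|$.

\emph{Part (iv).} We first show that, on average over $e\in S^2$ and $\tau\in[2^k,2^{k+1})$,
\begin{equation}\label{eq:avg}
\operatorname{mean}\ \tau^{-1}\|f\|^2_{S^2(X,X^*)}\lesssim\|f\|^2_{H^{\delta/2-1}}+k2^{-2k}\|f\|_2^2 .
\end{equation}
The squared norm is a constant times $\int|\hat f(\xi)|^2I(\xi)\,d\xi$, where
\[
I(\xi)=\int\sd(\eta)^{-2}\sd(\eta+\xi)^{-2}\,d\eta .
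\]
The region where $\eta$ or $\eta+\xi$ is farther than $\tau$ from $\Sigma$ contributes $O(\tau^{-1}\log\tau)$. Within distance $\tau$ of $\Sigma$ we have $\sd(\eta)^{-2}\lesssim\int_\Sigma\langle\eta-\eta_1\rangle^{-3}d\eta_1$. So the rest of $I(\xi)$ is at most
\[
C\iint_{\Sigma\times\Sigma}\frac{\log(2+|\xi-\eta_1+\eta_2|)}{\langle\xi-\eta_1+\eta_2\rangle^{3}}\,d\eta_1\,d\eta_2 .
\]
Fix the angle $\vartheta\in(0,\pi]$ between $\eta_1$ and $\eta_2$. Under the mean, $\eta_1-\eta_2$ has density $O((2^k\vartheta)^{-3})$ on a shell of radius comparable to $2^k\vartheta$. Integration against $2^{2k}d\vartheta$ gives a density $O(2^k|\cdot|^{-2})$. The mean of the double integral is therefore $O(2^k\langle\xi\rangle^{-2}\log^2(2+|\xi|))$. This proves \eqref{eq:avg}.

Put $E=\mu-\mu^{(k)}$. The vanishing moments and the Gagliardo--Nirenberg inequality give
\[
\|E\|_{H^{\delta/2-1}}\lesssim2^{-k(2+\delta/2)},\qquad\|E\|_2\lesssim2^{-k(1+\delta)},\qquad\|\nabla m^{(k)}\|_2\lesssim2^{k(1-\delta)} .
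\]
Together with \eqref{eq:rate}, these bound the right side of \eqref{eq:avg} as follows, for some $\gamma>0$:
\[
O(2^{-2n\gamma})\ \text{ for }f=\nabla(m^{(k)}-m^{(n)}),\ n\le k;\qquad O(2^{-2k\gamma})\ \text{ for }f=2^{2k}E .
\]
If $\rho\in H^\delta$, the same bounds hold for $\nabla(\rho^{(k)}-\rho^{(n)})$ and for $2^kE'$, where $E'=\rho-\rho^{(k)}$.

Multiply the left sides by $2^{n\gamma}$ and $2^{k\gamma}$ respectively, and sum over $n$ and over both media. The mean of the sum is bounded in $k$. By Fatou's lemma, for almost every $e$ the sum is bounded along some sequence $\tau\to\infty$. The circle $\Sigma$ is the same for $-e$.

Along this sequence, $\nabla m^\sharp$ and $\nabla\rho^{(k)}$ are $\tn\cdot$-limits of fixed smooth multipliers. They are thus of compact type, with the symbols defined in Section~\ref{sec:red}. Moreover, $\tau^2E$ and $\tau E'$ are negligible from $X$ to $X^*$.

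Finally, $\tau^{-1}\nabla_{\pm\tau}Q_\tau$ is uniformly bounded on $X$, and $\nabla_{\pm\tau}(1-Q_\tau)$ is uniformly bounded from $X$ to $L^2$. Insert this splitting on both sides of the bilinear form of $L_E$. The resulting terms factor through
\[
\tau^2E:X\to X^*,\qquad\tau E:X\to L^2,\qquad E:L^2\to L^2,
\]
or the transpose of the second map. The first map is negligible by the preceding paragraph, and the second by (ii), since $\|\tau E\|_q\to0$. The third tends to zero in norm because $\mu$ is continuous.

For bounded $f$, use the same splitting in
\[
\langle v\nabla f,v'\rangle=-\langle f\nabla_\tau v,v'\rangle-\langle fv,\nabla_{-\tau}v'\rangle .
\]
With $f=E'$, it shows that $\nabla E'$ is negligible. For a general bounded $\rho$, it shows with \eqref{eq:KSS} that $\tau^{-1}\nabla\rho$ depends continuously on $\rho$ in $L^q$. This sequence is negligible for smooth $\rho$, hence for every $\rho$. \qed

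\section{Boundary determination and extension}\label{app:bd}

\begin{proof}[Proof of Lemma~\ref{lem:ext}]
Let $x_0$ be a point at which the Lipschitz graph defining $\partial\Omega$ is differentiable. For $f\in C_c^\infty(\R^3;\R^3)$, put $f_r(x)=f((x-x_0)/r)$. Let $u_r^0$ and $u_r^\omega$ be the solutions with trace $f_r$ at frequencies $0$ and $\omega$.

The functions $r^{-1/2}u_r^0$ are bounded in $H^1$, and their traces tend to zero in $L^2$. They therefore tend to zero weakly in $H^1$ and strongly in $L^2$. Since $\|u_r^\omega\|_2\lesssim\|u_r^0\|_2$,
\[
\langle(\Lambda^\omega-\Lambda^0)f_r,f_r\rangle=-\omega^2\int\rho\,u_r^\omega\cdot u_r^0=o(r).
\]
So the two media have the same rescaled static energy $r^{-1}\langle\Lambda^0f_r,f_r\rangle$, up to $o(1)$.

The energy density is $2\mu|\tf\eps(u)|^2+k(\Div u)^2$, where $k=\lambda+2\mu/3$ lies in an interval $[k_-,k_+]\subset(0,\infty)$. The rescaled domains converge locally to a half-space. Let $\mathcal E(\mu,k)$ be the least energy in that half-space, for constant moduli and trace $f$. We claim that every limit point of the rescaled energy lies between $\mathcal E(\mu(x_0),k_-)$ and $\mathcal E(\mu(x_0),k_+)$.

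For the upper bound, use competitors $f+\phi$ with $\phi$ compactly supported in the open half-space. For the lower bound, subtract $f$ from the rescaled minimizers and extend by zero. These functions are bounded in $\dot H^1(\R^3)$ by Korn's inequality. Their weak limits vanish outside the half-space, and lower semicontinuity applies. If $k$ is continuous, the same argument gives the limit $\mathcal E(\mu(x_0),k(x_0))$.

Choose $f$ so that its trace on the boundary plane is nonzero, tangential and divergence free. Its harmonic extension is divergence free, so it is the minimizer for every $k$. Both bounds are then the same positive multiple of $\mu(x_0)$. Hence $\mu_1=\mu_2$ on $\partial\Omega$, by continuity.

In Theorem~\ref{thm:one}, $k$ is continuous. Choose $f$ whose harmonic extension is not divergence free. No minimizer is then divergence free, since it would be harmonic. So $\mathcal E$ is strictly increasing in $k$, and $k_1=k_2$ on $\partial\Omega$.

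Extend $\ell_2$ to a continuous $H^s$ function with compact support in $B_1$, using Stein's extension operator and a cutoff. Let $\ell_1=\ell_2$ outside $\Omega$. The difference vanishes on $\partial\Omega$, so it is continuous and its gradient is the zero extension of the interior gradient. On a Lipschitz domain, extension by zero preserves $H^\delta$ for $0<\delta<1/2$. Hence $\ell_1\in H^{1+\delta}$ for small $\delta$. Extend $\rho_j$ by zero, to which the same fact applies in Theorem~\ref{thm:two}.

In Theorem~\ref{thm:two}, put $k_j=1$ outside $\Omega$. In Theorem~\ref{thm:one}, extend $\log k_j$ in the same way as $\ell_j$. Composition with smooth functions preserves $H^s_{\rm loc}$ for $s>3/2$, which gives \eqref{eq:glue}.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AITY} D.~D. Ang, M. Ikehata, D.~D. Trong and M. Yamamoto, Unique continuation for a stationary isotropic Lam\'e system with variable coefficients, \emph{Comm. Partial Differential Equations} 23 (1998).
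\bibitem{CR} P. Caro and K.~M. Rogers, Global uniqueness for the Calder\'on problem with Lipschitz conductivities, \emph{Forum Math. Pi} 4 (2016), e2.
\bibitem{CJLT1} L. Chen, Y. Jiang, H. Liu and L. Tao, Determining $W^{1,2}$ conductivities for Calder\'on's problem in $\R^n$, arXiv:2610.01529.
\bibitem{CJLT2} L. Chen, Y. Jiang, H. Liu and L. Tao, Sharp nonuniqueness for Calder\'on's problem below $W^{1,2}$, arXiv:2612.48640.
\bibitem{DDDZ} H. Diao, Y. Dong, U. Durdiev and W. Zhou, Fixed-frequency and finite-time uniqueness in three-dimensional isotropic elasticity, arXiv:2611.07642.
\bibitem{DD} H. Diao and U. Durdiev, Unique determination of the Lam\'e parameters in three dimensions, arXiv:2610.14741.
\bibitem{DD2} H. Diao and U. Durdiev, Sharp stability for the Lam\'e parameters in three-dimensional isotropic elasticity, arXiv:2610.24053.
\bibitem{Esk} G. Eskin, Global uniqueness in the inverse scattering problem for the Schr\"odinger operator with external Yang--Mills potentials, \emph{Comm. Math. Phys.} 222 (2001), 503--531.
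\bibitem{ER} G. Eskin and J. Ralston, On the inverse boundary value problem for linear isotropic elasticity, \emph{Inverse Problems} 18 (2002), 907--921.
\bibitem{GS} C. Garoni and S. Serra-Capizzano, \emph{Generalized Locally Toeplitz Sequences: Theory and Applications}, Vol.~I, Springer, 2017.
\bibitem{Hab} B. Haberman, Uniqueness in Calder\'on's problem for conductivities with unbounded gradient, \emph{Comm. Math. Phys.} 340 (2015), 639--659.
\bibitem{HT} B. Haberman and D. Tataru, Uniqueness in Calder\'on's problem with Lipschitz conductivities, \emph{Duke Math. J.} 162 (2013), 497--516.
\bibitem{LLLN} C.-L. Lin, Y.-H. Lin, H. Liu and G. Nakamura, Reconstructing the Lam\'e moduli in three-dimensional isotropic elasticity, arXiv:2612.29064.
\bibitem{Nach} A.~I. Nachman, Reconstructions from boundary measurements, \emph{Ann. of Math.} 128 (1988), 531--576.
\bibitem{NU} G. Nakamura and G. Uhlmann, Global uniqueness for an inverse boundary problem arising in elasticity, \emph{Invent. Math.} 118 (1994), 457--474; erratum, 152 (2003), 205--207.
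\bibitem{OAI} OpenAI, Global uniqueness for the smooth isotropic elasticity inverse problem, preprint, 2026, github.com/openai/math.
\bibitem{Res} Yu.~G. Reshetnyak, Estimates for certain differential operators with finite-dimensional kernel, \emph{Siberian Math. J.} 11 (1970), 315--326.
\bibitem{Sim} B. Simon, \emph{Trace Ideals and Their Applications}, 2nd ed., American Mathematical Society, 2005.
\bibitem{SU} J. Sylvester and G. Uhlmann, A global uniqueness theorem for an inverse boundary value problem, \emph{Ann. of Math.} 125 (1987), 153--169.
\end{thebibliography}

\end{document}
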